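# A minimally almost periodic group acting freely on a compact space, and a negative answer to Katznelson's question

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a monothetic Polish group that has no non-trivial continuous character and acts freely on a compact metric space. Thus a minimally almost periodic abelian group need not be extremely amenable, which solves the Glasner–Pestov problem. We deduce that there is a Bohr dense set of integers whose Cayley graph has chromatic number 4. Hence Bohr recurrence does not imply topological recurrence, and the difference set of a syndetic set need not contain a Bohr set. This answers the question of Veech and Katznelson.

## 1. Introduction

Write $\mathbb T=\mathbb R/\mathbb Z$. An abelian topological group is *minimally almost periodic* if it has no non-trivial continuous character, that is, no non-trivial continuous homomorphism to $\mathbb T$.

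A standard source of such groups is Gould's small subgroup generating property (SSGP): the subgroups contained in any given neighbourhood of $0$ generate a dense subgroup [CG]. The abelian groups admitting a minimally almost periodic topology were classified in [DS]. Shakhmatov and Yañez [SY] completed the corresponding classification for SSGP topologies.

The main structural question about these groups has been whether the absence of characters forces fixed points. A topological group is *extremely amenable* if each of its continuous actions on a non-empty compact space has a fixed point. Every extremely amenable abelian group is minimally almost periodic.

> **The Glasner–Pestov problem** ([Gl]; [Pe, Questions 1 and 3]). Is there an abelian, or even monothetic, minimally almost periodic group that is not extremely amenable? Can such a group act freely on a compact space?

This problem is tied to an older one. A *Bohr set* is a non-empty set of the form $\{n\in\mathbb Z:n\theta\in O\}$, where $\theta\in\mathbb T^d$ and $O\subseteq\mathbb T^d$ is open. A set $S$ of integers is

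- *Bohr dense* if it meets every Bohr set;
- *Bohr recurrent* if it meets every Bohr set containing $0$;
- *topologically recurrent* if, for every minimal system $(X,T)$ and every non-empty open $O\subseteq X$, some $s\in S$ satisfies $O\cap T^sO\neq\emptyset$.

The graph $\mathrm{Cay}(\mathbb Z,S)$ joins $n$ to $n+s$ for all $n\in\mathbb Z$ and $s\in S$. A set of integers is *syndetic* if it has bounded gaps.

> **Katznelson's question** ([Ve], [Ka]; [Pe, Question 2]). Is every Bohr recurrent set topologically recurrent? Equivalently, must its Cayley graph have infinite chromatic number? Equivalently, if $B\subseteq\mathbb Z$ is syndetic, must $B-B$ contain a Bohr set containing $0$?

### Previous results

For the first problem, the natural families of examples turned out to be extremely amenable. This was proved for groups of measurable maps by Glasner [Gl] and Furstenberg–Weiss. It was proved for abelian $L_0$-groups over diffuse submeasures by Farah–Solecki [FS] and Sabok [Sa].

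For the second, Følner [Fø] showed that $B-B$ contains a Bohr neighbourhood of $0$ up to a set of density zero; see also [Ve]. Kříž [Kr] showed that the exceptional set cannot be removed if $B$ is only assumed to have positive density. Bohr recurrent sets are recurrent for nilsystems (Host–Kra–Maass [HKM]) and for certain skew products (Glasscock–Koutsogiannis–Richter [GKR]). Griesmer [Gr] gave equivalent forms of the question, and Alweiss [Al] disproved its analogue for multiple recurrence.

The two problems are recorded as open in 2026 in [Ya] and [Ak], respectively.

### New results

**Theorem A.** *There is an infinite, monothetic, minimally almost periodic Polish group that acts continuously, freely and minimally on a compact metric space. In particular, it is not extremely amenable.*

**Theorem B.** *There is a Bohr dense set $S$ of positive integers such that:*

1. *$\mathrm{Cay}(\mathbb Z,S)$ has chromatic number $4$;*
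2. *$S$ is not topologically recurrent;*
3. *$S\cap(B-B)=\emptyset$ for some syndetic $B\subseteq\mathbb Z$, so $B-B$ contains no Bohr set.*

The number 4 is optimal: no Bohr recurrent set has a 3-colourable Cayley graph (Lemma 8). Both theorems follow from the next one.

**Theorem C.** *There is a minimal homeomorphism $T$ of an infinite compact metric space $(X,d)$ such that, for every $\varepsilon>0$, the set*
$$U_\varepsilon=\Big\{n\ge0:\ \sup_{x\in X}d(T^nx,x)<\varepsilon\Big\}$$
*is Bohr dense.*

### Outline and sources

The core is Proposition 3. It gives a circle-equivariant map from a torus to a sphere *of fixed dimension* that is almost invariant under a set $V$ of translations, although no non-trivial character is almost invariant under $V$.

Characters are excluded by the small subgroup mechanism of [CG] and [SY], applied twice. The torus is $\mathbb T^q\times H$. The set $V$ contains the coordinate circles of $H$ and, modulo $H$, the coordinate circles of $\mathbb T^q$.

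The map is built from two ingredients. The first is a real function on $H$ that hardly depends on any single coordinate, yet has a gradient of definite size, near every point, along an action of $\mathbb R^4$ (Lemma 1). The second says that, for a suitable linear map $\mathbb R^4\to\mathbb R^q$, the image of every line through $0$ passes close to an integer vector with coordinate sum $1$ (Lemma 2). So whichever way the gradient points, a multiple of the function cancels the variation along $V$ of some character of $\mathbb T^q$. Gradients lie in $\mathbb R^4$, so these local choices can be patched together in bounded dimension. Section 4 then iterates the construction.

Insensitivity to single coordinates is an idea familiar from Kříž's example and Ruzsa's niveau sets. Section 4 uses marker techniques of Lindenstrauss [Li] and Gutman [Gu], in a way related to [ST]. The link between the two problems is due to Glasner [Gl]. The proofs below use only textbook results.

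**Notation.** We write $e(t)=e^{2\pi it}$, $\|t\|$ for the distance from $t$ to $\mathbb Z$, and $|\cdot|$ for the Euclidean norm. The unit sphere of $\mathbb C^r$ is $\mathbb S(\mathbb C^r)$, and $\mathbf e_1,\dots,\mathbf e_q$ is the standard basis of $\mathbb R^q$. We use repeatedly that every non-zero subgroup of $\mathbb T$ contains a point $t$ with $\|t\|>1/4$.

## 2. Two lemmas

**Lemma 1.** *There are a constant $C_0$ and a finite set $\mathcal N\subset\mathbb R^4$ with the following property. For every $\delta>0$ there are a finite-dimensional torus $H=\mathbb T^E$, a continuous homomorphism $\iota:\mathbb R^4\to H$, and continuous maps $\tau:H\to\mathbb R$ and $w:H\to\mathbb R^4$ such that, for all $z\in H$:*

- (a) *the function $y\mapsto\tau(z+\iota y)$ is smooth on $\mathbb R^4$, with gradient $w(z+\iota y)$;*
- (b) *$|w(z)|\le1$, and $|w(z+\iota y)-w(z)|\le C_0|y|$ for all $y\in\mathbb R^4$;*
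- (c) *$|w(z+\iota y)|\ge1/4$ for some $y\in\mathcal N$;*
- (d) *if $z'$ differs from $z$ in only one coordinate, then $|\tau(z)-\tau(z')|\le\delta$ and $|w(z)-w(z')|\le C_0\delta$.*

*Proof.* Put $c=1/32$. Fix a smooth function $\kappa\ge0$ on $\mathbb R^4$ with integral $1$, supported in $\{|y|\le c/4\}$. Let $C_0=\int|\nabla\kappa|$. Let $\mathcal N$ be a finite set such that every point of the closed unit ball is within $1/(4C_0)$ of $\mathcal N$. These choices do not depend on $\delta$.

Choose a positive integer $K$ with $4K^{-1/2}\le\delta$, and let $E=\{0,\dots,K-1\}^3$. For $y=(y_0,y')\in\mathbb R\times\mathbb R^3$ and $z\in H=\mathbb T^E$, set
$$(\iota y)_j=y_0+\frac{\langle j,y'\rangle}{K}\pmod 1,\qquad \psi(z)=2K^{-1/2}\sum_{j\in E}\cos(2\pi z_j).$$

*Step 1: $\psi$ is large somewhere on every orbit.* Fix $z$. We have
$$\psi(z+\iota y)=2K^{-1/2}\operatorname{Re}\big(e(y_0)Q(y')\big),\qquad Q(y')=\sum_{j\in E}e\big(z_j+\langle j,y'\rangle/K\big).$$
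By Parseval's identity, the mean of $|Q|^2$ over $[0,K]^3$ is $K^3$. Hence
$$\mu:=\max_y\psi(z+\iota y)=\max_y|\psi(z+\iota y)|=2K^{-1/2}\max|Q|\ge2K.\tag{1}$$
The number $\mu$ depends only on the orbit $z+\iota\mathbb R^4$. The function $y\mapsto\psi(z+\iota y)$ is $K\mathbb Z^4$-periodic, so it takes the value $\mu$ at some $y$ with $|y|\le K$.

In each variable, this function is a trigonometric polynomial with frequencies in $[-1,1]$. By Bernstein's inequality, each of its four partial derivatives is bounded by $2\pi\mu$. Therefore
$$|\psi(z+\iota y)-\psi(z)|\le4\pi\mu|y|.\tag{2}$$

*Step 2: a Lipschitz envelope.* Define
$$u(z)=\max_{y\in\mathbb R^4}\big(\psi(z+\iota y)-|y|\big).$$
Then $|u(z)-u(z')|\le\max_{x\in H}|\psi(z+x)-\psi(z'+x)|$. Thus $u$ is continuous, and changing one coordinate of $z$ changes $u(z)$ by at most $4K^{-1/2}\le\delta$. The triangle inequality and Step 1 give
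$$|u(z+\iota y)-u(z)|\le|y|,\qquad u(z)\ge\mu-K\ge\mu/2.\tag{3}$$

*Step 3: $u$ has slope one near every point.* Adding $1/2$ to $y_0$ changes the sign of $\psi(z+\iota y)$. So there is $t\in[0,1/2]$ such that $z^*=z+\iota(t,0,0,0)$ satisfies $\psi(z^*)=0$.

Let $y^*$ attain the maximum defining $u(z^*)$. By (3), $\psi(z^*+\iota y^*)\ge\mu/2$. By (2), $|y^*|\ge1/(8\pi)>c$. Put $v=cy^*/|y^*|$. Then
$$u(z^*+\iota v)\ge\psi(z^*+\iota y^*)-|y^*-v|=u(z^*)+c.\tag{4}$$

*Step 4: smoothing.* Set
$$\tau(z)=\int u(z+\iota y)\,\kappa(y)\,dy,\qquad w(z)=-\int u(z+\iota y)\,\nabla\kappa(y)\,dy.$$
Property (a) is the formula for differentiating a convolution. Properties (b) and (d) follow from Step 2.

By (3), $|\tau-u|\le c/4$, so (4) gives $\tau(z^*+\iota v)-\tau(z^*)\ge c/2$. By the mean value theorem, $|w(z+\iota y)|\ge1/2$ for some $y$ with $|y|\le1/2+c<1$. Replacing $y$ by a nearest point of $\mathcal N$ and using (b) gives (c). ∎

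**Lemma 2.** *For every $\varepsilon>0$ there are $q$ and $a_1,\dots,a_q\in\mathbb R^4$ with the following property. For every non-zero $\omega\in\mathbb R^4$ there are $\lambda\in\mathbb R$ and $\xi\in\mathbb Z^q$ such that*
$$\sum_{i=1}^q\xi_i=1\qquad\text{and}\qquad|\xi_i-\lambda\langle\omega,a_i\rangle|<\varepsilon\quad(1\le i\le q).\tag{5}$$

*Proof.* Take $q>\max(4,16/\varepsilon^2)$. Choose $a_1,\dots,a_{q-1}$ so that their $4(q-1)$ coordinates are algebraically independent over $\mathbb Q$. Put $a_q=-(a_1+\dots+a_{q-1})$.

Given $\omega\ne0$, let
$$x=(\langle\omega,a_i\rangle)_{i\le q}\in\mathbb R^q,\qquad\mathcal R=\{k\in\mathbb Q^q:\langle k,x\rangle=0\}.$$
Then $(1,\dots,1)\in\mathcal R$.

We claim that $\dim\mathcal R\le4$. Otherwise $\mathcal R$ contains independent vectors $k^{(1)},\dots,k^{(4)}$ with last coordinate $0$. The four vectors $\sum_{i<q}k^{(l)}_ia_i\in\mathbb R^4$ are orthogonal to $\omega$, so their determinant vanishes. This determinant is a polynomial with rational coefficients in the coordinates of $a_1,\dots,a_{q-1}$. It is not the zero polynomial, since some linear map $\mathbb R^{q-1}\to\mathbb R^4$ sends the $k^{(l)}$ to a basis. This contradicts algebraic independence.

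Let $L=\mathcal R^\perp\subseteq\mathbb R^q$, and let $\Pi$ be the orthogonal projection onto $L^\perp$. Since $\sum_i|\Pi\mathbf e_i|^2=\dim L^\perp\le4$, some $\mathbf e_{i_0}$ is within $2/\sqrt q<\varepsilon/2$ of $L$.

The space $L$ is the smallest rational subspace containing $x$. By Kronecker's theorem, $\mathbb Rx+(L\cap\mathbb Z^q)$ is dense in $L$. Hence there are $\lambda\in\mathbb R$ and $\zeta\in L\cap\mathbb Z^q$ with $|\mathbf e_{i_0}+\zeta-\lambda x|<\varepsilon$. The coordinates of $\zeta$ sum to $0$, so $\xi=\mathbf e_{i_0}+\zeta$ satisfies (5). ∎

## 3. Approximate eigenfunctions in bounded dimension

From now on, $r=16|\mathcal N|$. This is an absolute constant.

**Proposition 3.** *For every $\varepsilon_0>0$ there are a finite-dimensional torus $G$, a continuous homomorphism $\gamma:\mathbb T\to G$, a set $V\subseteq G$, and a continuous map $F:G\to\mathbb S(\mathbb C^r)$ such that:*

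- (a) *$F(x+\gamma(t))=e(t)F(x)$ for all $x\in G$ and $t\in\mathbb T$;*
- (b) *$|F(x+v)-F(x)|<\varepsilon_0$ for all $x\in G$ and $v\in V$;*
- (c) *every non-trivial continuous character of $G$ takes the value $1/2$ somewhere on $V$.*

*Proof.* Choose $\varepsilon>0$ with $64\sqrt r\,\varepsilon<\varepsilon_0$, and take $a_1,\dots,a_q$ from Lemma 2.

*Covering the possible gradients.* Let $\mathcal A=\{\omega\in\mathbb R^4:1/4\le|\omega|\le1\}$. For fixed $(\lambda,\xi)$, condition (5) is open in $\omega$. Since $\mathcal A$ is compact, there is $h>0$ such that, on each closed cube of side $2h$ meeting $\mathcal A$, condition (5) holds with a single pair $(\lambda,\xi)$.

Let $I$ be the finite set of $\nu\in\mathbb Z^4$ for which the cube $h\nu+[-h,h]^4$ meets $\mathcal A$. Choose such a pair $(\lambda_\nu,\xi^\nu)$ for each $\nu\in I$, and put
$$\varphi_\nu(\omega)=\max\big(0,\ 1-|\omega/h-\nu|_\infty\big).$$
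These functions are $(1/h)$-Lipschitz, take values in $[0,1]$, and have three further properties:

- (i) if $\varphi_\nu(\omega)\ne0$, then (5) holds for $\omega,\lambda_\nu,\xi^\nu$;
- (ii) if $\nu\ne\nu'$ and $\nu\equiv\nu'\pmod2$, then $\varphi_\nu\varphi_{\nu'}=0$;
- (iii) for each $\omega\in\mathcal A$, some $\nu\in I$ has $\varphi_\nu(\omega)\ge1/2$.

*The torus.* Choose first $\eta>0$ and then $\delta>0$ so that
$$\frac{C_0\eta}{h}\max_i|a_i|\le\varepsilon,\qquad\frac{C_0\delta}{h}\le\varepsilon,\qquad\frac{\delta}{\eta}\max_{\nu\in I}|\lambda_\nu|\le\varepsilon.\tag{6}$$
Take $H,\iota,\tau,w$ from Lemma 1 for this $\delta$. Let $G=\mathbb T^q\times H$ and $\gamma(t)=((t,\dots,t),0)$. Let $V=V_1\cup V_2$, where
$$V_1=\{(0,z):z\text{ has at most one non-zero coordinate}\},$$
$$V_2=\{(t\mathbf e_i,\ \iota(t\eta a_i)):|t|\le1,\ 1\le i\le q\}.$$

To check (c), write a character as $(s,z)\mapsto\langle k,s\rangle+\langle l,z\rangle$ with integer vectors $k,l$. If $l\ne0$, it maps $V_1$ onto $\mathbb T$. If $l=0$ and $k_i\ne0$, it equals $1/2$ at the point of $V_2$ with index $i$ and $t=1/(2k_i)$.

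*Local pieces.* For $\nu\in I$, define a continuous function on $G$ by
$$g_\nu(s,z)=\varphi_\nu(w(z))\;e\Big(\langle\xi^\nu,s\rangle-\frac{\lambda_\nu}{\eta}\,\tau(z)\Big).$$
Since $\sum_i\xi_i^\nu=1$, we have $g_\nu(x+\gamma(t))=e(t)g_\nu(x)$. We claim that
$$|g_\nu(x+v)-g_\nu(x)|\le(1+2\pi)\varepsilon<8\varepsilon\qquad(x\in G,\ v\in V).\tag{7}$$

Suppose $v\in V_1$. By Lemma 1(d) and (6), the cutoff $\varphi_\nu(w(z))$ and the argument of $e(\cdot)$ each change by at most $\varepsilon$. This gives (7).

For $V_2$, put $z_t=z+\iota(t\eta a_i)$ and write
$$g_\nu(s+t\mathbf e_i,z_t)=\varphi_\nu(w(z_t))\,e(\vartheta(t)).$$
By Lemma 1(b) and (6), the first factor is $\varepsilon$-Lipschitz in $t$. By Lemma 1(a), the phase $\vartheta$ is smooth, with
$$\vartheta'(t)=\xi^\nu_i-\lambda_\nu\langle w(z_t),a_i\rangle.$$
By (i), $|\vartheta'(t)|<\varepsilon$ wherever the first factor is non-zero. So the product is a Lipschitz function of $t$ whose derivative has modulus at most $(1+2\pi)\varepsilon$ almost everywhere. This proves (7).

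*Assembly.* Define $\tilde F:G\to\mathbb C^r$, with coordinates indexed by $(p,y)\in(\mathbb Z/2)^4\times\mathcal N$, by
$$\tilde F_{p,y}(s,z)=\sum_{\nu\in I,\ \nu\equiv p\ (\mathrm{mod}\ 2)}g_\nu(s,z+\iota y).$$
By (ii), each sum has at most one non-zero term at any given point. By Lemma 1(b),(c), for every $z$ there is $y\in\mathcal N$ with $w(z+\iota y)\in\mathcal A$. Hence (iii) gives $|\tilde F|\ge1/2$ everywhere.

For $v\in V$, at most two indices $\nu$ contribute to $\tilde F_{p,y}(x+v)-\tilde F_{p,y}(x)$. So (7) gives $|\tilde F(x+v)-\tilde F(x)|\le16\sqrt r\,\varepsilon$.

Let $F=\tilde F/|\tilde F|$. Then (a) holds, and
$$|F(x+v)-F(x)|\le\frac{2\,|\tilde F(x+v)-\tilde F(x)|}{|\tilde F(x)|}\le64\sqrt r\,\varepsilon<\varepsilon_0.\qquad∎$$

We now pass to the integers. Call $P\subseteq\mathbb Z$ *$\varepsilon$-detecting* if, for every $\theta\in\mathbb T$ with $\|\theta\|\ge\varepsilon$, some $p\in P$ satisfies $\|p\theta\|>1/4$.

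**Corollary 4.** *For all $\alpha\in\mathbb T$ and $\varepsilon>0$ there are a continuous map $b:\mathbb R\to\mathbb S(\mathbb C^r)$ and a finite $\varepsilon$-detecting set $P$ such that*
$$|b(t+1)-e(\alpha)b(t)|\le\varepsilon,\qquad|b(t+p)-b(t)|\le\varepsilon\qquad(t\in\mathbb R,\ p\in P).$$

*Proof.* Apply Proposition 3 with $\varepsilon_0=\varepsilon$. The set
$$O=\{v\in G:\max_x|F(x+v)-F(x)|<\varepsilon\}$$
is open and contains $V\cup\{0\}$. Choose $\beta\in\gamma(\alpha)+O$ generating a dense subgroup of $G$. Choose a continuous homomorphism $t\mapsto\beta_t$ from $\mathbb R$ to $G$ with $\beta_1=\beta$, and put $b(t)=F(\beta_t)$. The first inequality follows from Proposition 3(a). The second holds for every $p$ in $P_\infty=\{p\in\mathbb Z:p\beta\in O\}$.

Let $\theta\ne0$, and let $\Lambda$ be the closure of $\mathbb Z(\beta,\theta)$ in $G\times\mathbb T$. It projects onto $G$. There are two cases.

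- If this projection is not injective, then $\Lambda$ contains a point $(0,t)$ with $\|t\|>1/4$.
- If it is injective, then $\Lambda$ is the graph of a continuous character sending $\beta$ to $\theta\neq0$. By Proposition 3(c), $\Lambda$ contains a point $(v,1/2)$ with $v\in V$.

In both cases $\Lambda$ meets the open set $O\times\{t:\|t\|>1/4\}$. So some $p\in P_\infty$ satisfies $\|p\theta\|>1/4$. By compactness of $\{\theta:\|\theta\|\ge\varepsilon\}$, a finite subset of $P_\infty$ is $\varepsilon$-detecting. ∎

## 4. Proof of Theorem C

We turn the maps $b$ into almost equivariant self-maps of one fixed system, which can then be composed. Fix an irrational $\alpha$ with $|e(\alpha)-1|>1$, and put
$$Y=\mathbb S(\mathbb C^{2r}),\qquad Ry=e(\alpha)y.$$
The map $R$ is an isometry of $Y$. The next two lemmas are versions of results in [Li] and [Gu]; we include their proofs.

**Lemma 5.** *Let $T$ be a homeomorphism of a compact metric space $X$, and let $A\subseteq X$ be an open set meeting every backward orbit. Then there is a continuous $t:X\to\mathbb R$ such that $t(Tx)=t(x)+1$ whenever $Tx\notin A$.*

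*Proof.* By compactness, $X=\bigcup_{0\le k<N}T^kA$ for some $N$. Shrinking this finite open cover gives a compact $A'\subseteq A$ with $X=\bigcup_{0\le k<N}T^kA'$. Choose a continuous $\rho:X\to[0,N]$ equal to $0$ on $A'$ and to $N$ outside $A$. Set
$$t(x)=\min_{k\ge0}\big(k+\rho(T^{-k}x)\big).$$
Then $t\le N-1$. So only the terms with $k<N$ matter, and $t$ is continuous. Moreover,
$$t(Tx)=\min\big(\rho(Tx),\ t(x)+1\big).$$
If $Tx\notin A$, then $\rho(Tx)=N\ge t(x)+1$, as required. ∎

**Lemma 6.** *For every positive integer $N$ there is an open set $A\subseteq Y$ that meets every backward $R$-orbit and satisfies $\overline A\cap R^k\overline A=\emptyset$ for $1\le k\le N$.*

*Proof.* Give the projective space $Y/\mathbb T$ the metric $\bar d([y],[y'])=\min_t|y-e(t)y'|$. It is bi-Lipschitz equivalent to a Riemannian metric. By comparing volumes, there is a constant $C_1$ such that, for every $\rho>0$, a $\rho$-separated set has at most $C_1$ points in any closed ball of radius $2\rho$.

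Choose $\rho>0$ so small that
$$2\rho\,C_1(2N+1)<1,\qquad|e(k\alpha)-1|>2\rho\quad(1\le k\le N).$$
Let $[y_1],\dots,[y_n]$ be a maximal set with pairwise distances at least $\rho$. We successively multiply the representatives $y_i$ by scalars $e(t)$ to arrange that
$$|y_i-R^ky_j|>2\rho\qquad(j<i,\ |k|\le N).$$

To see that this is possible, fix $j$ and $k$, and consider the set of $t\in\mathbb T$ with $|e(t)y_i-R^ky_j|\le2\rho$. It is empty unless $\bar d([y_i],[y_j])\le2\rho$. Any two of its points satisfy $4\|t-t'\|\le|e(t)-e(t')|\le4\rho$, so its measure is at most $2\rho$. The excluded values of $t$ therefore have total measure at most $2\rho\,C_1(2N+1)<1$.

Let $A$ be the union of the open balls of radius $\rho$ about the $y_i$. Since $|y_i-R^ky_j|>2\rho$ for all $i,j$ and $1\le k\le N$, the required disjointness holds. By maximality, $A$ meets every circle $\{e(t)y:t\in\mathbb T\}$. Every backward $R$-orbit is dense in its circle, so it meets $A$. ∎

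**Lemma 7.** *For every $\varepsilon>0$ there are a continuous map $\Phi:Y\to Y$ and a finite $\varepsilon$-detecting set $P$ such that*
$$|\Phi(Ry)-R\Phi(y)|\le\varepsilon,\qquad|\Phi(R^py)-\Phi(y)|\le\varepsilon\qquad(y\in Y,\ p\in P).$$

*Proof.* Take $b$ and $P$ from Corollary 4 with $\varepsilon/2$ in place of $\varepsilon$. Choose positive integers $M$ and $L$ with $P\subseteq[-M,M]$ and $L\ge\pi M/\varepsilon$. Put $D=L+M$.

Take $A_1$ from Lemma 6 with $N=4D+1$, and let $A_2=R^{2D+1}A_1$. The compact sets
$$B_i=\bigcup_{|k|\le D}R^k\overline{A_i}\qquad(i=1,2)$$
are disjoint. Let $t_i:Y\to\mathbb R$ be given by Lemma 5 for $R$ and $A_i$.

Choose a continuous $\sigma_0:Y\to[0,1]$ equal to $0$ on $B_1$ and to $1$ on $B_2$. Put
$$\sigma=\frac1L\sum_{l=0}^{L-1}\sigma_0\circ R^l,\qquad\phi=(\phi_1,\phi_2)=\Big(\sin\frac{\pi\sigma}2,\ \cos\frac{\pi\sigma}2\Big).$$
Since $|\sigma\circ R-\sigma|\le1/L$, we have
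$$|\phi(R^ky)-\phi(y)|\le\varepsilon/2\qquad(|k|\le M).\tag{8}$$

If $R^ky\in A_i$ for some $|k|\le M$, then $R^ly\in B_i$ for all $0\le l<L$, and so $\phi_i(y)=0$. Consequently,
$$\phi_i(y)\ne0\quad\Longrightarrow\quad t_i(R^ky)=t_i(y)+k\ \text{ for all }|k|\le M.\tag{9}$$

Define
$$\Phi(y)=\big(\phi_1(y)\,b(t_1(y)),\ \phi_2(y)\,b(t_2(y))\big)\in\mathbb C^r\oplus\mathbb C^r.$$
This is a unit vector, so $\Phi$ maps $Y$ to $Y$. By (8) and (9), for $|k|\le M$ the point $\Phi(R^ky)$ is within $\varepsilon/2$ of
$$\big(\phi_1(y)\,b(t_1(y)+k),\ \phi_2(y)\,b(t_2(y)+k)\big).$$
For $k=1$, this vector is within $\varepsilon/2$ of $R\Phi(y)$. For $k\in P$, it is within $\varepsilon/2$ of $\Phi(y)$. ∎

*Proof of Theorem C.* We construct continuous maps $f_J:Y\to Y$ for $J\ge0$, and finite $(1/j)$-detecting sets $P_j$ for $j\ge1$, such that
$$\min_y|f_J(Ry)-f_J(y)|>1,\qquad\max_y|f_J(R^py)-f_J(y)|<\frac1j\quad(1\le j\le J,\ p\in P_j).\tag{10}$$

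Let $f_0$ be the identity. Given $f_{J-1}$, take $\Phi$ and $P$ from Lemma 7 for a small $\varepsilon\le1/J$. Set $f_J=f_{J-1}\circ\Phi$ and $P_J=P$. Since $R$ is an isometry,
$$|\Phi(R^ky)-R^k\Phi(y)|\le|k|\varepsilon\qquad(k\in\mathbb Z).$$
The map $f_{J-1}$ is uniformly continuous, and (10) for $J-1$ consists of finitely many strict inequalities. These therefore persist for $f_J$ when $\varepsilon$ is small enough. The new inequalities, for $p\in P_J$, also hold for small $\varepsilon$, because $|\Phi(R^py)-\Phi(y)|\le\varepsilon$. This completes the induction.

Give $Y^{\mathbb Z}$ the metric $d(x,x')=\sup_n2^{-|n|}|x_n-x'_n|$, and let $T$ be the shift. Let $\Omega$ be the set of $x\in Y^{\mathbb Z}$ satisfying
$$|x_{n+1}-x_n|\ge1,\qquad|x_{n+p}-x_n|\le1/j\qquad(n\in\mathbb Z,\ j\ge1,\ p\in P_j).$$
This set is closed and shift-invariant. It is non-empty: for fixed $y\in Y$, it contains every cluster point of the sequences $(f_J(R^ny))_{n\in\mathbb Z}$ as $J\to\infty$.

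Let $X\subseteq\Omega$ be a minimal subsystem. Then $T$ has no fixed point in $X$, and
$$\sup_{x\in X}d(T^{|p|}x,x)\le1/j\qquad(p\in P_j).\tag{11}$$

Let $b\mathbb Z$ be the Bohr compactification of $\mathbb Z$. A set of integers is Bohr dense exactly when it is dense in $b\mathbb Z$. Put $\Lambda=\bigcap_{\varepsilon>0}\overline{U_\varepsilon}$, with closures taken in $b\mathbb Z$. Since $0\in U_\varepsilon$ and $U_{\varepsilon/2}+U_{\varepsilon/2}\subseteq U_\varepsilon$, the set $\Lambda$ is a non-empty closed subsemigroup of a compact group. Hence it is a subgroup.

Suppose $\Lambda\ne b\mathbb Z$. Then some non-trivial continuous character $\chi$ of $b\mathbb Z$ vanishes on $\Lambda$. Put $\theta=\chi(1)\ne0$. By compactness, there is $\varepsilon>0$ such that $\|n\theta\|<1/4$ for all $n\in U_\varepsilon$. Take $j$ with $1/j<\min(\varepsilon,\|\theta\|)$. Some $p\in P_j$ has $\|p\theta\|>1/4$, whereas $|p|\in U_\varepsilon$ by (11). This is a contradiction. So every $U_\varepsilon$ is Bohr dense.

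Finally, if $X$ were finite, it would be a cycle of length $k\ge2$. Then $U_\varepsilon\subseteq k\mathbb Z$ for small $\varepsilon$, contradicting Bohr density. ∎

## 5. Proofs of Theorems A and B

Let $(X,T)$ be as in Theorem C.

*Proof of Theorem A.* With the topology of uniform convergence, $\mathrm{Homeo}(X)$ is a Polish group acting continuously on $X$. Let $\Gamma$ be the closure of $\{T^n:n\in\mathbb Z\}$ in it. This is an infinite monothetic Polish group, and it acts minimally on $X$.

Each $g\in\Gamma$ commutes with $T$, so its fixed point set is closed and $T$-invariant. That set is therefore empty or all of $X$. Hence the action is free.

Let $\chi$ be a continuous character of $\Gamma$, and put $\theta=\chi(T)$. By continuity, some $U_\varepsilon$ is disjoint from $\{n:\|n\theta\|>1/4\}$. If $\theta\ne0$, the latter is a Bohr set, contrary to Theorem C. So $\theta=0$, and $\chi$ is trivial by density. ∎

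In particular, the topology that $\mathbb Z$ inherits from $\Gamma$ is metrizable and minimally almost periodic, but not extremely amenable.

The lower bound in Theorem B is a standard winding number argument (compare [KS]), included for completeness.

**Lemma 8.** *If $\mathrm{Cay}(\mathbb Z,S)$ is $3$-colourable, then some $\theta\in\mathbb T$ satisfies $\|s\theta\|\ge1/3$ for all $s\in S$.*

*Proof.* We may assume $S\neq\emptyset$. Symmetrizing and dividing by the greatest common divisor, we may also assume that $S=-S$ generates $\mathbb Z$. Let $c:\mathbb Z\to\mathbb Z/3$ be a proper colouring. Give the step from $n$ to $n+s$ the weight $\sigma_s(n)\in\{\pm1\}$ congruent to $c(n+s)-c(n)$ modulo $3$.

Interchanging two consecutive steps of a walk preserves its total weight, because the two sums involved lie in $\{-2,0,2\}$ and are congruent modulo $3$.

Suppose $s_1+\dots+s_\ell=0$ with $s_i\in S$. For $s\in S$, compare the walks from $n$ with steps $(s_1,\dots,s_\ell,s)$ and $(s,s_1,\dots,s_\ell)$. This shows that the weight $W$ of the closed walk with steps $s_1,\dots,s_\ell$ does not depend on its starting point. Also $W\equiv0\pmod3$ and $W\equiv\ell\pmod2$, so $6$ divides $3\ell+W$.

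Let $m_s\in[-1,1]$ be the value of a fixed translation-invariant mean on $\sigma_s$. Then $\sum_im_{s_i}=W$, so $\sum_i(1/2+m_{s_i}/6)\in\mathbb Z$. Thus $s\mapsto1/2+m_s/6\in[1/3,2/3]$ extends to a homomorphism $\mathbb Z\to\mathbb T$. ∎

*Proof of Theorem B.* Since $T$ has no fixed point, there is a non-empty open $A\subseteq X$ with $\overline A\cap T\overline A=\emptyset$. By minimality, $A$ meets every backward orbit. Take $t$ from Lemma 5, and cover $X$ by the four closed sets
$$X_0=\overline A,\qquad X_i=\Big\{x\notin A:\ \frac{t(x)}2\in\Big[\frac{i-1}3,\frac i3\Big]+\mathbb Z\Big\}\quad(i=1,2,3).$$
If $Tx\notin A$, then $t(Tx)/2=t(x)/2+1/2$. Hence $X_i\cap TX_i=\emptyset$ for all four indices $i$. By compactness, there is $\varepsilon>0$ such that $d(Tx,x')\ge2\varepsilon$ whenever $x$ and $x'$ lie in the same $X_i$.

Put $S=1+U_\varepsilon$. This is a Bohr dense set of positive integers. For $s\in S$ we have $d(T^sx,Tx)<\varepsilon$, so
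$$d(T^sx,x')>\varepsilon\qquad(s\in S,\ \ x,x'\in X_i,\ \ 0\le i\le3).\tag{12}$$

Fix $x_*\in X$, and colour $n\in\mathbb Z$ by the least $i$ with $T^nx_*\in X_i$. By (12), this is a proper 4-colouring of $\mathrm{Cay}(\mathbb Z,S)$. By Lemma 8, three colours do not suffice. This proves (1).

Taking $x'=x$ in (12) shows that $T^s$ moves every point by more than $\varepsilon$. So the open ball $O$ of radius $\varepsilon/2$ about $x_*$ satisfies $O\cap T^sO=\emptyset$ for all $s\in S$. This proves (2).

Finally, $B=\{n\in\mathbb Z:T^nx_*\in O\}$ is syndetic by minimality, and $(B-B)\cap S=\emptyset$. This proves (3). ∎
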